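# Generic smoothness of the dead core for reactions of fractional order

Claude

*Autonomous unpublished manuscript*

## Abstract

Under a reaction of order $0<q<1$, the concentration in a catalyst may vanish on a set, the dead core, whose boundary can be singular. We show that these singularities are not generic if $n\le5$ and $q$ is arbitrary, or if $q\le1/3$ and $n$ is arbitrary. In these cases the boundary of the dead core is $C^\infty$ for almost every boundary datum and for an open dense set of domains. This is the analogue of Schaeffer's conjecture for root-type kinetics. For $n\le3$ it suffices to vary the Thiele modulus. In the remaining cases we prove that, generically, the singular set has dimension at most $n-6$ and contains no point with a unique blow-up.

## 1 Introduction

### 1.1 The reactor and its dead core

In the model of Aris [Ari75], the concentration of a reactant in a catalyst $\Omega$ solves
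$$\Delta w=\lambda w^q\ \text{ in }\Omega,\qquad w=1\ \text{ on }\partial\Omega, \tag{1.1}$$
where $\sqrt\lambda$ is the Thiele modulus. If $0<q<1$, the reactant may be exhausted on a set, called the *dead core* [BSS84; Día85].

The thesis [GC17] studies how the reactor responds to a change of shape. Its estimates near the dead core (Section 3.1.4) assume that this set has a $C^1$ boundary, and Remark 3.4 there warns that the assumption can fail. We ask whether the failure can survive a perturbation of the reactor.

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a smooth bounded domain, and let $\kappa=2/(1-q)$. After multiplying $w$ by a constant, (1.1) is the case of constant $g$ in
$$\Delta u=f(u):=\kappa(\kappa-1)u^q,\quad u\ge0\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega. \tag{1.2}$$
For $g\in\mathcal G=\{g\in C(\partial\Omega):g>0\}$, let $u_g$ be the solution and $N_g=\{u_g=0\}$.

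A *blow-up* at $p\in\partial N_g$ is a limit of $r^{-\kappa}u_g(p+r\,\cdot)$ along a sequence $r\to0$. The point is *regular* if some blow-up is a half-space solution $(x\cdot e)_+^\kappa$, and *singular* otherwise. Near regular points $\partial N_g$ is a $C^\infty$ hypersurface. We write $\Sigma_g$ for the singular set.

### 1.2 Statement of the main results

Fix any $g_0\in\mathcal G$ and any sequence $(\phi_l)$ whose span $\mathcal D$ is dense in $C(\partial\Omega)$, with $\sum\|\phi_l\|_\infty<\min g_0$. *Almost every $g$* refers to the law of $g_0+\sum\xi_l\phi_l$, where the $\xi_l$ are independent and uniform in $[-1,1]$.

**Theorem 1.1.** *Let $n\ge2$ and $0<q<1$. For almost every $g$:*

*i) there is no point of $\Sigma_g$ at which the blow-up is unique;*

*ii) $\dim_{\mathcal H}\Sigma_g\le n-6$, which for $n\le5$ means $\Sigma_g=\emptyset$.*

**Theorem 1.2.** *Assume that $n\le5$ or $q\le1/3$.*

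*i) For almost every $g$ we have $\Sigma_g=\emptyset$. Such data are open and dense in $\mathcal G$ and in $\mathcal G\cap C^\infty(\partial\Omega)$.*

*ii) Given $\lambda>0$, the smooth bounded domains for which (1.1) has no singular points are open and dense in the $C^\infty$ topology.*

**Theorem 1.3.** *Let $n\le3$ and $0<q<1$. In every $\Omega$, problem (1.1) has no singular points for $\lambda$ outside a closed null subset of $(0,\infty)$.*

When $n\ge6$ and $q>1/3$ we do not prove that $\Sigma_g$ is generically empty. Theorem 1.1 reduces that question to the uniqueness of blow-ups.

### 1.3 Literature review of the problem

**The obstacle problem.** For $q=0$, Schaeffer [Sch74] conjectured that singular points are not generic. This was proved for $n=2$ by Monneau [Mon03], for $n\le4$ by Figalli, Ros-Oton and Serra [FRS20], and for $n=5$ in a preprint of Kim [Kim26]. Fernández-Real and Yu [FY23] obtained generic results in the range $-1\le q<0$.

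**Root-type kinetics.** For $0<q<1$, the regular set was studied in [AP86; DS21; RR25], and the convexity of blow-ups goes back to [Bon01; WY22]. The singular blow-ups are not polynomials and their classification is delicate [SY25]. We know of no generic regularity theorem in the literature for this range.

**Tools.** Section 3 uses Simon's method [Sim83]. We recall that Carducci and Tortone have announced uniqueness of blow-ups for this equation, by epiperimetric inequalities. We quote this from memory, do not use it, and claim no priority for Theorem 3.1. Section 6 follows the Sard-type scheme of [Mon03; FRS20]. Counting unstable Jacobi fields is also the basis of generic regularity results for minimal hypersurfaces [LW25].

### 1.4 An informal approach

Take two solutions with nearby singular points, and translate one of them so that the points coincide. Their difference is then $O(|x|^\kappa)$. However, the linearized equation has $n+1$ solutions of degree less than $\kappa$, and the boundary data can excite all of them. Since a translation has only $n$ parameters, the singular data have codimension at least one.

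This count needs a fixed blow-up, and a variant of it is needed for $|x_n|^\kappa$. The points with several blow-ups form a small set, which we treat using the concavity of $f$.

### 1.5 A comment on the notation

A *solution* is a nonnegative solution of $\Delta u=f(u)$. We set $F(s)=\int_0^sf$, $f'(0)=\infty$ and $\infty\cdot0=0$. The norm of $L^2(\mathbb S)$, where $\mathbb S=\partial B_1$, is $\|\cdot\|$. We write $[v]_r^2=|B_r|^{-1}\int_{B_r}v^2$.

## 2 Cones and their Jacobi fields

### 2.1 Some known results

Solutions are locally $C^{2,q}$ and obey the comparison principle. If $u,u'$ are solutions, then $|u-u'|$ is subharmonic. We use two further facts, with constants depending only on $n$ and $q$.

**(A) Growth** [AP86]. If $u$ is a solution in $B_{2r}(p)$ and $u(p)=0$, then $\sup_{B_r(p)}u\le Cr^\kappa$. If $p\in\partial\{u>0\}$, then also $\sup_{B_r(p)}u\ge r^\kappa/C$.

**(B) Flatness** [AP86; DS21; RR25]. If a solution is close enough to $(x_n)_+^\kappa$ in $L^\infty(B_1)$, its free boundary in $B_{1/2}$ is a $C^\infty$ graph made of regular points.

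By (A) and (B), a limit of singular points of locally uniformly converging solutions is singular.

Let $\mu=\kappa(\kappa+n-2)$ and $\beta=n+2\kappa-2$. For $c\ge0$ on $\mathbb S$ put
$$\mathcal F(c)=\int_{\mathbb S}\Big(\tfrac12|\nabla c|^2-\tfrac\mu2c^2+F(c)\Big),\qquad \mathcal M(c)=-\Delta_{\mathbb S}c-\mu c+f(c).$$
At a free boundary point $p$, the function $c(t,\theta)=e^{\kappa t}u(p+e^{-t}\theta)$ is bounded in $C^{2,q}$ for large $t$. It satisfies
$$c_{tt}-\beta c_t=\mathcal M(c),\qquad \frac d{dt}\Big(\mathcal F(c)-\tfrac12\|c_t\|^2\Big)=-\beta\|c_t\|^2. \tag{2.1}$$
This is a form of the monotonicity formula of Weiss [Wei99]. It shows that blow-ups are *cones*, that is, nonzero $\kappa$-homogeneous solutions.

Cones other than half-space solutions are called *singular*. By (A) and (B), they form a compact set.

### 2.2 The structure of a singular cone

For a solution $u$, let $L=\Delta-f'(u)$. In $\{u>0\}$ we have
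$$L\partial_eu=0,\qquad L\partial_{ee}u=f''(u)(\partial_eu)^2\le0,\qquad Lu^q=-q(1-q)u^{q-2}|\nabla u|^2. \tag{2.2}$$

**Lemma 2.1.** *Cones are convex. The zero set of a singular cone is a linear subspace, along which the cone is invariant.*

*Proof.* Let $\rho>0$ and $\chi$ be homogeneous of the same degree $d>0$, with $L\rho\le0\le L\chi$ in $\{u>0\}$. Assume that $\chi$ is continuous and vanishes on $Z=\{u=0\}$. Testing with $\chi_\varepsilon=(\chi-\varepsilon)_+$ on $\mathbb S$ and using Picone's identity,
$$\int_{\mathbb S}\Big(\rho^2|\nabla_{\mathbb S}(\chi_\varepsilon/\rho)|^2-\frac{L\rho}{\rho}\chi_\varepsilon^2\Big)\le\varepsilon\, d(d+n-2)\int_{\mathbb S}\chi_\varepsilon .$$
Letting $\varepsilon\to0$, we find that $L\rho=0$ and $\chi/\rho$ is locally constant on $\{\chi>0\}$.

On $Z$ the matrix $D^2u$ is nonnegative and traceless, hence zero. By Euler's identity, $\nabla u\ne0$ in $\{u>0\}$. So the choice $\rho=u^q$, $\chi=-\partial_{ee}u$ proves convexity.

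It follows that $u^{1/\kappa}$ is subadditive, and therefore $\partial_eu\le0$ for $e\in Z$. If $Z$ is a subspace, this gives the invariance.

Otherwise there is $e\in Z$ with $-e\notin Z$. Then $\{u>0\}$ is connected, since the ray from any of its points in the direction $-e$ stays in it. By the strong maximum principle, $\rho=-\partial_eu$ is positive there. The choice $\chi=\pm\partial_iu$ shows that $\nabla u$ has a fixed direction, so $u$ is a half-space solution. ∎

Thus, in coordinates $x=(x',y)\in\mathbb R^k\times\mathbb R^{n-k}$, a singular cone is a function $u_0(x')$ that is positive for $x'\ne0$. We call $k$ its *rank* and $\{x'=0\}$ its *spine*. The cones of rank one are the rotations of $|x_n|^\kappa$.

### 2.3 Jacobi fields

The potential $V_0=f'(u_0)$ is comparable to $|x'|^{-2}$. A *Jacobi field* is a function $h$ with locally finite energy $\int|\nabla h|^2+V_0h^2$ that solves $\Delta h=V_0h$ off the spine.

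Cutting off at distance $\delta$ from the spine costs at most $C\int_{|x'|<2\delta}(|\nabla h|^2+V_0h^2)$, which tends to zero. So the equation may be tested with any compactly supported function of finite energy.

Let $\psi_j$ be the eigenfunctions of $-\Delta_{\mathbb S}+V_0$, with eigenvalues $d_j(d_j+n-2)$, $d_j>0$. We call the $d_j$ the *degrees*. By separation of variables, a Jacobi field in $B_1$ has the form $\sum a_jr^{d_j}\psi_j$. Hence
$$[h]_r^2=\sum b_jr^{2d_j},\qquad b_j\ge0. \tag{2.3}$$

**Lemma 2.2.**

*i) If $u_0=|x_n|^\kappa$, the homogeneous Jacobi fields of degree less than $\kappa+1$ span the $2n$-dimensional space*
$$\mathcal J=\operatorname{span}\{(x_n)_\pm^{\kappa-1},\ x_i(x_n)_\pm^{\kappa-1}:i<n\}.$$

*ii) If $k\ge2$, there is a positive Jacobi field $h_0(x')$ of degree $\nu\in(\kappa-2,\kappa-1)$. The space*
$$\mathcal J=\operatorname{span}\{h_0,\ y_jh_0,\ \partial_{x_i'}u_0\}$$
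*has dimension $n+1$, and its degrees are at most $\nu+1<\kappa$. Every Jacobi field of degree $\kappa$ has the form $h(x')+\sum y_jh_j(x')$, where $h$ and $h_j$ are Jacobi fields of degrees $\kappa$ and $\kappa-1$.*

*Proof.* By difference quotients and Caccioppoli's inequality, the $y$-derivatives of a Jacobi field are Jacobi fields. Since degrees are positive, a homogeneous Jacobi field is a polynomial in $y$. Its top coefficients are Jacobi fields depending only on $x'$.

For $k=1$, the only such fields are the combinations of $(x_n)_\pm^{\kappa-1}$. This gives i).

For $k\ge2$, let $h_0$ come from the ground state on $\mathbb S^{k-1}$, so that $\nu$ is the lowest degree. The functions $\partial_{x_i'}u_0$ are independent and change sign, so $\nu<\kappa-1$. The function $u_0^q$ has degree $\kappa-2$ and satisfies $Lu_0^q<0$. Testing this with $h_0$ on $\mathbb S^{k-1}$ gives $\nu>\kappa-2$. Hence fields of degree $\kappa$ are affine in $y$. ∎

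**Definition.** A cone of rank $k\ge2$ is *nonresonant* if $k=n$, or if the only Jacobi fields $h(x')$ of degree $\kappa-1$ are the derivatives $\partial_eu_0$.

**Lemma 2.3.** *A cone of rank $k\ge2$ is nonresonant if $k\le3$ or if $q\le1/3$.*

*Proof.* We work in $\mathbb R^k$. If $q\le1/3$, then $\kappa-1\le2$. Since $V_0>0$, the min-max principle shows that at most $k+1$ eigenfunctions on $\mathbb S^{k-1}$ have degree at most $2$. These are $h_0$ and the $k$ derivatives of $u_0$.

Now let $k\le3$. By (2.2) and the strong maximum principle, $D^2u_0>0$ off the origin. So $z=\nabla u_0(x')$ is a diffeomorphism of $\mathbb R^k\setminus\{0\}$.

Given a Jacobi field $h$ of degree $\kappa-1$, write $h=\psi(\nabla u_0)$. The function $\psi$ is $1$-homogeneous, so $z\cdot\nabla\psi=\psi$ and
$$0=Lh=\operatorname{tr}\big((D^2u_0)^2D^2\psi\big).$$
After division by a positive function, this equation is uniformly elliptic.

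If $k=2$, then $D^2\psi$ has rank at most one and must vanish. If $k=3$, we use that every $1$-homogeneous $W^{2,2}_{loc}$ solution of a uniformly elliptic equation $a_{ij}\partial_{ij}\psi=0$ in $\mathbb R^3$ is linear [HNY03]. In both cases $h=\partial_eu_0$. ∎

### 2.4 The difference of two solutions

The difference $v=u-u'$ of two solutions satisfies
$$\Delta v=Vv,\qquad V=\int_0^1f'(u'+sv)\,ds\ge0. \tag{2.4}$$
Caccioppoli's inequality bounds $\int|\nabla v|^2+Vv^2$ locally in terms of $\int v^2$.

If $u,u'\to u_0$ uniformly, then $V\to V_0$ locally uniformly off the spine. By Fatou's lemma, normalized differences converge in $L^2_{loc}$ to a Jacobi field, up to a subsequence.

**Lemma 2.4.** *Let $u_0$ be a singular cone and let $\gamma>0$ not be a degree. There is $\varepsilon>0$ with the following property. Let $u,u'$ be solutions in $B_1$ with $|u-u_0|,|u'-u_0|\le\varepsilon|x|^\kappa$, and let $v=u-u'$. If $[v]_{1/2}\ge2^{-\gamma}[v]_1$, then $[v]_{2^{-l}}\ge2^{-l\gamma}[v]_1$ for all $l\ge1$.*

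*Proof.* By scaling, it suffices to prove $[v]_{1/4}\ge2^{-\gamma}[v]_{1/2}$. If this fails as $\varepsilon\to0$, we obtain a Jacobi field with
$$[h]_{1/2}=1,\qquad [h]_1\le2^\gamma,\qquad [h]_{1/4}\le2^{-\gamma}.$$
By (2.3) and the Cauchy–Schwarz inequality, $[h]_{1/2}^2\le[h]_1[h]_{1/4}$, with equality only for homogeneous $h$. So $h$ is homogeneous of degree $\gamma$, a contradiction. ∎

## 3 Uniqueness of blow-ups

**Theorem 3.1.** *If a blow-up $u_0$ at $p$ has rank one or is nonresonant, it is the only blow-up at $p$. In the case of rank one,*
$$u(p+x)=u_0(x)+O(|x|^{\kappa+\alpha})$$
*for some $\alpha=\alpha(n,q)\in(0,1)$.*

The proof rests on a one-sided Łojasiewicz inequality. Let $c_0=u_0|_{\mathbb S}$.

**Lemma 3.2.** *For such a cone there are $\varepsilon,C>0$ and $\vartheta\in(0,1]$ such that*
$$\mathcal F(c)-\mathcal F(c_0)\le C\|\mathcal M(c)\|^{1+\vartheta}$$
*whenever $0\le c\in C^2(\mathbb S)$, $|c-c_0|\le\varepsilon$ and $\|\mathcal M(c)\|\le1$. In the case of rank one, $\vartheta=1$.*

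*Proof for rank one.* Let $u_0=|x_n|^\kappa$ and $h_e=(\theta\cdot e)_+^\kappa$. Since $\mathcal M(h_e)=0$,
$$\mathcal F(sh_e)=\Big(s^{1+q}-\tfrac{1+q}2s^2\Big)\int F(h_e)\le\mathcal F(h_e)=\tfrac12\mathcal F(c_0).$$
For $s_\pm$ near $1$ and $e_\pm$ near $\pm e_n$, let $c^*$ and $c_*$ be the maximum and the minimum of $s_+h_{e_+}$ and $s_-h_{e_-}$. The function $c_*$ is supported in a thin lune, so $\mathcal F(c_*)\ge0$ by Poincaré's inequality. Therefore
$$\mathcal F(c^*)=\mathcal F(s_+h_{e_+})+\mathcal F(s_-h_{e_-})-\mathcal F(c_*)\le\mathcal F(c_0).$$

Let $\Pi$ be the projection of $L^2(\mathbb S)$ onto $\mathcal J$. We have $c_*=O(|e_++e_-|^\kappa)$. Hence the continuous map $(s_\pm,e_\pm)\mapsto\Pi c^*$ is differentiable at $(1,\pm e_n)$. Its differential is invertible, because $(\theta_n)_\pm^\kappa$ and $\theta_i(\theta_n)_\pm^{\kappa-1}$ project onto a basis of $\mathcal J$. By Brouwer's theorem we can choose $c^*$ close to $c_0$ so that $v=c^*-c$ is orthogonal to $\mathcal J$.

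By Lemma 2.2, the form $\int|\nabla v|^2+(V_0-\mu)v^2$ is coercive on $\mathcal J^\perp$. By compactness, it remains so with $f'(c_0+\delta)$ in place of $V_0$, for small $\delta>0$. If $\varepsilon$ is small, then $c,c^*\le c_0+\delta$. Since $f'$ decreases, Taylor's formula gives
$$\mathcal F(c^*)\ge\mathcal F(c)+\langle\mathcal M(c),v\rangle+\|v\|^2/C.$$
Hence $\mathcal F(c)\le\mathcal F(c_0)+C\|\mathcal M(c)\|^2$. ∎

*Proof for nonresonant cones.* Let $\mathcal F_k,\mathcal M_k$ be the corresponding objects on $\mathbb S^{k-1}$. They are analytic near the smooth positive function $\varphi_0=u_0|_{\mathbb S^{k-1}}$. Let $K'$ be the kernel of $D\mathcal M_k(\varphi_0)$.

The Lyapunov–Schmidt reduction gives an analytic family $\varphi_\zeta=\varphi_0+\zeta+o(\zeta)$, for small $\zeta\in K'$, such that
$$\mathcal M_k(\varphi_\zeta)=\nabla\Phi(\zeta)\in K',\qquad\Phi(\zeta)=\mathcal F_k(\varphi_\zeta).$$
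By the Łojasiewicz inequality, $|\Phi(\zeta)-\Phi(0)|\le C|\nabla\Phi(\zeta)|^{1+\vartheta}$.

Let $c_\zeta$ be the trace on $\mathbb S$ of $|x'|^\kappa\varphi_\zeta(x'/|x'|)$. Then $\mathcal M(c_\zeta)=|x'|^{\kappa-2}\nabla\Phi(\zeta)$. From the identity $\mathcal F(c)=\int\frac12c\,\mathcal M(c)+F(c)-\frac12cf(c)$ we also get $\mathcal F(c_\zeta)=C_{n,k}\Phi(\zeta)$.

Let $K$ be the space of Jacobi fields of degree $\kappa$. By Lemma 2.2 and nonresonance, it is spanned by $|x'|^\kappa K'$ and by the infinitesimal rotations $y_j\partial_{x_i'}u_0$. The inverse function theorem gives a small $\zeta$ and a small rotation $O$ such that, with $c^*=c_\zeta\circ O$, the function $v=c-c^*$ is orthogonal to $K$.

We claim that, for small $\varepsilon$,
$$\|v\|+|\nabla\Phi(\zeta)|\le C\|\mathcal M(c)\|. \tag{3.1}$$
If not, take a sequence of counterexamples with $\varepsilon\to0$. With $V$ as in (2.4),
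$$(-\Delta_{\mathbb S}-\mu+V)v=\mathcal M(c)-\mathcal M(c^*).$$
Divide by the left side of (3.1). The energies are bounded, so in the limit we find $w\perp K$ of finite energy and $\eta\in K'$ with
$$\|w\|+|\eta|=1,\qquad(-\Delta_{\mathbb S}-\mu+V_0)w=-|x'|^{\kappa-2}\eta .$$
Testing with $|x'|^\kappa\eta\in K$ gives $\eta=0$. Then $w\in K$, so $w=0$. This contradiction proves (3.1).

Finally, $\mathcal F+\frac\mu2\|\cdot\|^2$ is convex, so
$$\mathcal F(c)\le\mathcal F(c^*)+\|\mathcal M(c)\|\,\|v\|+\tfrac\mu2\|v\|^2.$$
We conclude by (3.1) and the inequality for $\Phi$. ∎

*Proof of Theorem 3.1.* Take $p=0$. By (2.1),
$$E(t):=\mathcal F(c)-\tfrac12\|c_t\|^2-\mathcal F(c_0)=\beta\int_t^\infty\|c_t\|^2 .$$
Choose a large $t_0$ with $c(t_0)$ close to $c_0$. Put $t_l=t_0+3l$ and $a_l=E(t_l)$.

The function $\dot u=\kappa u-x\cdot\nabla u$ vanishes on the dead core and solves $L\dot u=0$ outside it. So $|\dot u|$ is subharmonic, and Caccioppoli's inequality gives
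$$\int_{t_l+1}^{t_l+2}\|c_{tt}\|^2\le C\int_{t_l}^{t_{l+1}}\|c_t\|^2.$$
Hence $\|\mathcal M(c(t))\|^2\le C(a_l-a_{l+1})$ for some $t\in(t_l,t_{l+1})$.

As long as $|c-c_0|\le\varepsilon$, Lemma 3.2 yields
$$a_{l+1}^\sigma\le C(a_l-a_{l+1}),\qquad\sigma=\tfrac2{1+\vartheta}\in[1,2).$$
Treating the cases $a_{l+1}\ge a_l/2$ and $a_{l+1}<a_l/2$ separately, we deduce
$$\int_{t_l}^{t_{l+1}}\|c_t\|\le C\sqrt{a_l-a_{l+1}}\le C\big(a_l^{1-\sigma/2}-a_{l+1}^{1-\sigma/2}\big).$$
The right side telescopes. Moreover, a single step moves $c$ by at most $C\sqrt{a_0}$ in $L^2$, and the functions $c(t)$ are uniformly Lipschitz. By induction, for a suitable $t_0$, the curve $c$ never leaves the neighbourhood and has finite length. It therefore converges to $c_0$.

If $\sigma=1$, the $a_l$ decay geometrically. This gives the rate in $L^2$, and then in $L^\infty$ because $|u-u_0|$ is subharmonic. ∎

## 4 Differentiation with respect to the data

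Fix $g\in\mathcal G$ and write $u=u_g$, $N=N_g$, $D=\Omega\setminus N$. Let $\mathcal V$ be the space of $z\in H_0^1(\Omega)$ with $\int f'(u)z^2<\infty$, endowed with the energy norm. Its elements vanish a.e. on $N$. By (A), $f'(u)\ge\operatorname{dist}(\cdot,N)^{-2}/C$ near $N$. The cut-off argument of Section 2.3 shows that $C_c^\infty(D)$ is dense in $\mathcal V$.

**Lemma 4.1.** *For each $\phi\in C(\partial\Omega)$ there is a unique $v=H_g\phi\in H^1_{loc}(\Omega)$ such that $f'(u)v^2\in L^1_{loc}(\Omega)$, $Lv=0$ in $D$, and $v$ attains the boundary value $\phi$ continuously. It satisfies $|v|\le\|\phi\|_\infty$. If $g_j,g_j'\to g$ and $(g_j-g_j')/t_j\to\phi$ uniformly, then*
$$(u_{g_j}-u_{g_j'})/t_j\to H_g\phi\quad\text{in }L^2(\Omega).$$

*Proof.* The difference of two such functions is $C^1$ up to $\partial\Omega$, so it belongs to $\mathcal V$. By density its energy is zero. This proves uniqueness.

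The quotients are bounded by $\|g_j-g_j'\|_\infty/|t_j|$ and solve (2.4). Their potentials tend to $f'(u)$ locally uniformly in $D$, tend to $\infty$ on $N$, and are bounded near $\partial\Omega$. By Caccioppoli's inequality, Fatou's lemma and boundary regularity, every limit point has the stated properties. ∎

**Remark.** For power kinetics, this gives uniqueness in the linearized problem (3.51) of [GC17] with no hypothesis on the dead core. A related differentiability theorem is due to Christof [Chr24].

The next lemma is an approximation result of Runge type.

**Lemma 4.2.** *Let $u_0$ be a singular cone, $h$ an entire Jacobi field and $\eta>0$. There are $R,\varepsilon>0$ with the following property. Suppose that $\overline{B_{2Rr}(p)}\subset\Omega$ and*
$$|u_g(p+x)-u_0(x)|\le\varepsilon|x|^\kappa\quad\text{for }|x|\le2Rr.$$
*Then $\|(H_g\phi)(p+r\,\cdot)-h\|_{L^2(B_1)}<\eta$ for some $\phi\in\mathcal D$.*

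*Proof.* Let $c_*>0$ be such that $c_*|x|^\kappa$ is a solution. Fix $R>1$ with $c_*(R-1)^\kappa>1+\max_{\overline B_1}u_0$. Take $\varepsilon\le1$ and rescale so that $p=0$ and $r=1$.

Suppose that the conclusion fails. Then there is $G\in L^2(B_1)$ of norm one, with $\int Gh\ge\eta$, that is orthogonal to $H_g\phi$ for every $\phi\in\mathcal D$. By density, it is orthogonal to $H_g\phi$ for every continuous $\phi$.

Let $\Gamma\in\mathcal V$ be the weak solution of $-L\Gamma=G$. Green's formula gives
$$0=\int G\,H_g\phi=-\int_{\partial\Omega}\phi\,\partial_\nu\Gamma\qquad\text{for all }\phi.$$
So $\Gamma$ has zero Cauchy data on $\partial\Omega$. By unique continuation, it vanishes in each component of $D\setminus\overline B_1$ that reaches $\partial\Omega$.

Any other component $U$ has $\partial U\subset N\cup\partial B_1$. If $z\in U$ and $|z|\ge R$, then $u\le c_*|x-z|^\kappa$ on $\partial U$. By comparison $u(z)=0$, which is false. Thus $\Gamma$ is supported in $\overline B_R$. By Poincaré's inequality, its energy is bounded by a constant depending only on $R$.

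If counterexamples exist with $\varepsilon\to0$, we pass to weak limits. We obtain $G$ with $\int Gh\ge\eta$, and a compactly supported $\Gamma$ of finite energy with $-\Delta\Gamma+V_0\Gamma=G$ off the spine. Testing this equation with $h$, and the equation of $h$ with $\Gamma$, gives $\int Gh=0$. This is a contradiction. ∎

## 5 Removing the points with a unique blow-up

### 5.1 A countable decomposition

For a singular cone $u_0$, let $\mathcal J$ be as in Lemma 2.2. Choose $\gamma$ as follows:

- if the rank is at least two, $\gamma\in(\nu+1,\kappa)$ is any number that is not a degree;
- if the rank is one, $\gamma=\kappa+\alpha/2$.

All degrees in $\mathcal J$ are less than $\gamma$. By (2.3), every nonzero $v\in\mathcal J$ satisfies
$$[v]_{1/2}>2^{-\gamma}[v]_1. \tag{5.1}$$
Fix a basis of $\mathcal J$. Choose $\eta$ so small that any functions $\eta$-close to this basis in $L^2(B_1)$ are independent, and all their nontrivial combinations satisfy (5.1). Let $\varepsilon(u_0)$ be small enough for Lemma 2.4, and for Lemma 4.2 applied to this basis.

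For $M\in\mathbb N$ we consider two kinds of closed sets. In both, $\operatorname{dist}(p,\partial\Omega)\ge2/M$ and the inequality is required for $|x|\le1/M$.

**(a)** For a cone $u_0$ of rank at least two, the set of $(g,\omega)$, with $\omega=p$, such that
$$|u_g(p+x)-u_0(x)|\le\varepsilon(u_0)|x|^\kappa.$$

**(b)** The set of $(g,\omega)$, with $\omega=(p,e)\in\Omega\times\mathbb S$, such that
$$\big|u_g(p+x)-|e\cdot x|^\kappa\big|\le M|x|^{\kappa+\alpha}.$$

Countably many balls $\{\|\cdot-u_0\|_{L^\infty(\mathbb S)}<\varepsilon(u_0)\}$ cover the cones of rank at least two. With Theorem 3.1, it follows that countably many of the sets (a) and (b) account for all singular points with a unique blow-up.

In case (a), $\omega$ has $n$ parameters and $\dim\mathcal J=n+1$. In case (b), it has $2n-1$ parameters and $\dim\mathcal J=2n$.

### 5.2 The Lipschitz estimate

**Proposition 5.1.** *Let $Z$ be a set of type (a) or (b). Each point of $Z$ has a closed neighbourhood $\mathcal N$, a subspace $X\subset\mathcal D$ with $\dim X=\dim\mathcal J$, and a constant $C$ such that*
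$$\|g-g'\|_\infty\le C|\omega-\omega'|$$
*whenever $(g,\omega),(g',\omega')\in Z\cap\mathcal N$ and $g-g'\in X$.*

*Proof.* Let $(\bar g,\bar\omega)$ be the point, with spatial component $\bar p$. In case (a), put $O=I$. In case (b), assume $\bar e=e_n$ and choose rotations $O=O(e)$, smooth in $e$ near $e_n$, with $O(e)e_n=e$ and $O(e_n)=I$.

Fix $r>0$ with $2Rr\le1/M$. In case (b), require also $M(2Rr)^\alpha\le\varepsilon(|x_n|^\kappa)$. Lemma 4.2 gives a subspace $X\subset\mathcal D$ of dimension $\dim\mathcal J$ such that $(H_{\bar g}\phi)(\bar p+r\,\cdot)$ satisfies (5.1) for every nonzero $\phi\in X$.

If the estimate fails, there are points $(g_j,\omega_j)$ and $(g_j',\omega_j')$ of $Z$, tending to $(\bar g,\bar\omega)$, with $g_j-g_j'\in X$ and
$$t_j:=\|g_j-g_j'\|_\infty>j\,|\omega_j-\omega_j'|.$$
Along a subsequence, $(g_j-g_j')/t_j\to\phi\in X\setminus\{0\}$. We align the two singular points by setting
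$$v_j(x)=\frac{u_{g_j}(p_j+rO_jx)-u_{g_j'}(p_j'+rO_j'x)}{t_j}.$$
The solutions are uniformly Lipschitz near $\bar p$. Replacing $(p_j',O_j')$ by $(p_j,O_j)$ therefore changes $v_j$ by $O(1/j)$. By Lemma 4.1,
$$v_j\to(H_{\bar g}\phi)(\bar p+r\,\cdot)\quad\text{in }L^2(B_1).$$
So $v_j$ satisfies (5.1) for large $j$.

The equation is invariant under rigid motions and scaling. Hence $v_j$ is a multiple of the difference of two solutions to which Lemma 2.4 applies, and
$$[v_j]_{2^{-l}}\ge2^{-l\gamma}[v_j]_1>0\qquad\text{for all }l.$$
On the other hand, $v_j=O(|x|^\kappa)$ in case (a), where $\gamma<\kappa$. In case (b), $v_j=O(|x|^{\kappa+\alpha})$ and $\gamma<\kappa+\alpha$. Both cases are contradictory. ∎

*Proof of Theorem 1.1 i).* Let $E\subset\mathcal G$ be the projection of $Z\cap\mathcal N$. It is relatively closed, because $\omega$ ranges over a compact set.

By Proposition 5.1, each slice $E\cap(g+X)$ is a Lipschitz image of a subset of a manifold of dimension $\dim X-1$. So it is Lebesgue-null in $g+X$.

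The space $X$ lies in the span of finitely many $\phi_l$. Conditioning on the other coefficients and applying Fubini's theorem, $E$ has probability zero. By the Lindelöf property, countably many such sets $E$ contain every datum having a singular point with a unique blow-up. ∎

## 6 Monotone families of data

Let $\phi>0$ be continuous on $\partial\Omega$. Put $u_t=u_{g+t\phi}$, for $t$ in a compact interval on which the data are positive.

### 6.1 Concavity and a quadratic estimate

**Lemma 6.1.** *There is $C$ such that, if $p_1$ is singular for $u_{t_1}$ and $u_{t_2}(p_2)=0$, then*
$$t_2-t_1\le C|p_2-p_1|^2.$$

*Proof.* Let $d=\operatorname{dist}(\cdot,\partial\Omega)$. Choose $\delta>0$ so that all the $u_t$ are bounded below by a positive constant in $\{d\le4\delta\}$. We may assume that $t_2>t_1$ and that $h=p_2-p_1$ satisfies $|h|\le\delta/2$.

In $\{d<4\delta\}$ the potential in (2.4) is bounded. A barrier then gives
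$$u_{t_2}-u_{t_1}\ge b\,(t_2-t_1)\quad\text{in }\{d\le3\delta\},$$
with $b>0$ independent of $t_1$ and $t_2$.

For $s\in(0,1)$ and $|z|\le\delta/2$, define in $\{d\ge2\delta\}$
$$\psi(x)=(1-s)\,u_{t_1}(x-sh-z)+s\,u_{t_2}\big(x+(1-s)h-z\big).$$
Since $f$ is concave, $\Delta\psi\le f(\psi)$. Also $\psi(p_1+sh+z)=0$. On $\{d=2\delta\}$, the interior $C^2$ bound for $u_{t_1}$ gives
$$\psi\ge u_{t_1}+bs(t_2-t_1)-C_1s|h|^2-C_1|z|.$$

Suppose that $b(t_2-t_1)\ge2C_1|h|^2$. Then there is $\eta>0$ such that $\psi\ge u_{t_1}$ on $\{d=2\delta\}$ whenever $|z|\le\eta s$. By comparison, $u_{t_1}$ vanishes in $B_{\eta s}(p_1+sh)$ for every $s\in(0,1)$. So every blow-up at $p_1$ vanishes in $B_\eta(h)$, contrary to Lemma 2.1. ∎

In particular, a point $p$ is singular for at most one value $t=\tau(p)$, and
$$|\tau(p)-\tau(p')|\le C|p-p'|^2. \tag{6.1}$$

### 6.2 Dimension of the strata

**Lemma 6.2.** *Let $S_m$ be the set of points $p$ that are singular for $u_{\tau(p)}$ and whose blow-ups all have rank at least $n-m$. Then $\dim_{\mathcal H}S_m\le m$.*

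*Proof.* Suppose that two singular cones satisfy $u_0\le u_1(\cdot-z)$ or $u_0\ge u_1(\cdot-z)$. We claim that $u_0(z)=0$.

The first case is immediate. In the second, $u_1(-z)=0$, so $u_1$ is invariant along $z$ and $u_0\ge u_1$. Green's formula gives
$$\int_{\mathbb S}\big(u_1f(u_0)-u_0f(u_1)\big)=0.$$
The integrand is negative wherever $u_0>u_1>0$, and $u_1>0$ almost everywhere. So $u_0=u_1$, and the claim follows.

Call $p$ *$\delta$-conical at scale $r$* if $r^{-\kappa}u_{\tau(p)}(p+r\,\cdot)$ is $\delta$-close to a singular cone in $L^\infty(B_{1/\delta})$. For each $\delta$, every point of $S_m$ has this property at all small scales.

Fix $\varepsilon>0$ and $p\in S_m$. There is $\delta>0$ such that, for every $r<\delta$, the points of $S_m\cap B_r(p)$ that are $\delta$-conical at scale $r$ lie within $\varepsilon r$ of an $m$-plane through $p$. Otherwise, since the family is ordered, a blow-up would produce cones $u_0,u_1$ as above, with $z$ at distance at least $\varepsilon$ from the spine of $u_0$.

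Thus $S_m$ is a countable union of sets which, in all small balls of radius $r$ centred on them, lie within $\varepsilon r$ of an $m$-plane. The usual iterated covering bounds their dimension by $m+o(1)$ as $\varepsilon\to0$. ∎

### 6.3 Proof of the main results

*Proof of Theorem 1.1 ii).* By Lemma 2.3 and Theorem 3.1, a singular point with more than one blow-up belongs to $S_{n-4}$. There are no such points if $n\le3$.

Let $s>n-4$ with $s\ge2$. By Lemma 6.2, we can cover $S_{n-4}$ by balls of radii $r_i$ with $\sum r_i^s$ arbitrarily small. By (6.1), each ball meets $\tau^{-1}(t)$ only for $t$ in an interval of length $Cr_i^2$. Therefore the upper integral satisfies
$$\int^*\mathcal H^{s-2}_\infty\big(S_{n-4}\cap\tau^{-1}(t)\big)\,dt\le C\sum r_i^s .$$
For almost every $t$, the set $S_{n-4}\cap\tau^{-1}(t)$ thus has dimension at most $n-6$. If $n\le5$ we may take $s=2$, and the set is empty.

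Since limits of singular points are singular, the map $g\mapsto\mathcal H^\sigma_\infty(\Sigma_g)$ is upper semicontinuous for every $\sigma\ge0$. So the data violating ii) form a Borel set. Remove from it the null Borel set found in the proof of i), and take a positive $\phi\in\mathcal D$. What remains meets every line $g+\mathbb R\phi$ in a null set. Fubini's theorem completes the proof. ∎

*Proof of Theorem 1.2.* If $n\le5$, apply Theorem 1.1 ii). If $q\le1/3$, all blow-ups at singular points are unique by Lemma 2.3 and Theorem 3.1, and we apply Theorem 1.1 i).

The data with $\Sigma_g=\emptyset$ form an open set, because limits of singular points are singular. They are dense, because $g_0$ is arbitrary and we may take smooth $\phi_l$ with $\|\phi_l\|_{C^l}\le\eta2^{-l}$, for any small $\eta$.

Openness in ii) holds for the same reason. For density, let $a$ be the constant datum corresponding to $\lambda$. By Hopf's lemma, the level set $\{u_a=(1-\varepsilon)a\}$ tends to $\partial\Omega$ in $C^\infty$ as $\varepsilon\to0$.

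Given $\varepsilon$, take $g$ very close to $a$ with $\Sigma_g=\emptyset$. The same level set of $u_g$ bounds a domain $\Omega'\supset N_g$ that is close to $\Omega$ in $C^\infty$. With $\ell=(1-\varepsilon)^{1/\kappa}$, the function $\ell^{-\kappa}u_g(\ell\,\cdot)$ solves (1.2) in $\Omega'/\ell$ with datum $a$, and it has no singular points. ∎

*Proof of Theorem 1.3.* Varying $\lambda$ amounts to varying a constant datum $t$. The exceptional values form a closed set. By Lemma 6.2 and (6.1), $\tau(S_1)$ is null. This settles $n=2$.

For $n=3$, the points with a blow-up $|e(p)\cdot x|^\kappa$ remain. By Theorem 3.1, they split into countably many sets of small diameter, on each of which the inequality in (b) holds with a fixed $M$ and $|e(p)-e_0|\le1/4$ for a fixed $e_0$.

Let $p,p'$ belong to one of these sets, with $\tau(p')\ge\tau(p)$. Then $u_{\tau(p)}(p')=0$, so
$$|e(p)\cdot(p'-p)|^\kappa\le M|p'-p|^{\kappa+\alpha}.$$
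Hence the set lies in a Lipschitz graph over $e_0^\perp$. We may therefore regard $\tau$ as a function satisfying (6.1) on a compact set $A\subset\mathbb R^2$. It maps null sets to null sets.

Let $p$ be a density point of $A$ and let $l\in\mathbb N$. Every $p'\in A$ close enough to $p$ is joined to $p$ by a chain in $A$ of $l$ steps, each of length at most $3|p-p'|/l$. Hence
$$|\tau(p')-\tau(p)|\le9C|p-p'|^2/l .$$
By Vitali's covering theorem, the image of the density points has measure $O(1/l)$. So $\tau(A)$ is null. ∎

## 7 Some follow-up questions

The restriction "$n\le5$ or $q\le1/3$" comes only from resonant cones, which have rank between $4$ and $n-1$. Do they exist, and if so, are they unique as blow-ups? By Theorem 1.1 i), any further uniqueness theorem extends Theorem 1.2 to the same range of $n$ and $q$.

We also do not know whether Theorem 1.3, where only the Thiele modulus varies, holds for $n\ge4$.
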